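\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{\Large\bf Spikes of many segregated components in $\bbr^2$:\\ a honeycomb theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We study the optimal partition problem
$$
\inf\Big\{\sum_{i=1}^kc_\ve(D_i)\ :\ D_1,\dots,D_k\subset\Omega\ \text{open and pairwise disjoint}\Big\},
$$
where $\Omega\subset\bbr^2$ is bounded and $c_\ve(D)$ is the ground state energy of $-\ve^2\Delta u+u=u^3$ in $H^1_0(D)$. It describes a $k$-component focusing Gross--Pitaevskii system under infinite repulsion. We prove the honeycomb conjecture for this energy whenever the area per component exceeds a fixed multiple of $\ve^2$. Among periodic partitions, the regular hexagonal tiling is the exact and unique minimizer. In a bounded domain it gives the limit of the optimal energy as $k\to\infty$, and almost all cells of an optimal partition are close to regular hexagons. No convexity, connectedness or regularity is required of the cells. The proof locates the spikes by matching exponentially small energy bounds, and it makes the matching exact by means of multipliers on the edges of the Voronoi diagram of the spikes.

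\vspace{4mm}\noindent{\bf Keywords:} Optimal partition; Honeycomb conjecture; Spike; Competitive elliptic system; Variational method.

\section{Introduction}

The subject of this paper is the problem
$$
m_{k,\ve}(\Omega)=\inf\Big\{\sum_{i=1}^kc_\ve(D_i):D_i\subset\Omega\text{ open, nonempty, pairwise disjoint}\Big\}.\eqno{(\mathcal{P}_{k,\ve})}
$$
Here $\Omega\subset\bbr^2$ is a bounded open set, $\ve>0$, and
$$
c_\ve(D)=\inf_{u\in H^1_0(D)\setminus\{0\}}\ \max_{t>0}\int_D\Big(\frac{t^2}{2}(\ve^2|\nabla u|^2+u^2)-\frac{t^4}{4}u^4\Big)dx
$$
is the least energy of a nontrivial solution of $-\ve^2\Delta u+u=u^3$ in $H_0^1(D)$. We write $c=c_1$, so that $c_\ve(D)=\ve^2c(D/\ve)$.

Problem $(\mathcal{P}_{k,\ve})$ comes from the system
$$
-\ve^2\Delta u_i+u_i=u_i^3+\beta u_i\sum_{j\ne i}u_j^2,\qquad u_i\in H_0^1(\Omega),\quad i=1,\dots,k,
$$
which models a mixture of $k$ Bose--Einstein condensates. As $\beta\to-\infty$, the components of least energy solutions acquire disjoint supports, and these form an optimal partition. This limit and the partition problem were analysed by Conti, Terracini and Verzini \cite{CTV02,CTV03}.

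For small $\ve$ each component is a spike, and its position is decided by exponentially small terms of the energy. A single spike goes to a point farthest from the boundary, by Ni and Wei \cite{NW95}; see also \cite{DF99}. Two repelling spikes solve a packing problem for two balls. This was shown by Noussair and Wei \cite{NoW97} and Dancer, Santra and Wei \cite{DSW11} for nodal solutions, by Lin and Wei \cite{LW05} for systems, and by Wu and Zou \cite{WZ18} for a critical system in $\bbr^4$. In these results the number of spikes is fixed and $\ve\to0$.

When the number of components is large, one expects the cells to become regular hexagons. This is the \emph{honeycomb conjecture} for optimal partitions. Caffarelli and Lin \cite{CL07} stated it with the first Dirichlet eigenvalue as the cost of a cell; see \cite{BBO09,BHV10} for numerical evidence and for the version with the maximum in place of the sum. For geometric costs it is a theorem. Hales \cite{H01} treated the perimeter, and Bucur and Fragal\`a \cite{BF19} the Cheeger constant. For costs defined by a boundary value problem, the results that we know assume that the cells are convex. This is the case in the work of Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV18}, where the statement for the Dirichlet eigenvalue also depends on a polygonal Faber--Krahn inequality, and in \cite{BF19b} for Robin eigenvalues. Convexity is a real restriction, since the interfaces of an optimal partition are free boundaries and are curved in general.

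To our knowledge, it has remained open whether the honeycomb is optimal among \emph{all} partitions for any cost given by a Dirichlet ground state energy. We prove that it is for $(\mathcal{P}_{k,\ve})$, provided that the area per cell is at least a fixed multiple of $\ve^2$. Our first result is an exact inequality in the plane. Let $H_r$ be the open regular hexagon with centre $0$ and inradius $r$. For a lattice $\Lambda\subset\bbr^2$, let $|\Lambda|$ be the area of $\bbr^2/\Lambda$.

\begin{theorem}\label{thm1}
There is $r_0>0$ such that for each $r\ge r_0$ there is $\kappa>0$ with the following property. Let $\Lambda$ be a lattice, and let $D_1,\dots,D_k$ be nonempty bounded open sets such that the sets $D_i+\lambda$, $1\le i\le k$, $\lambda\in\Lambda$, are pairwise disjoint. Then
\begin{equation}\label{main}
\sum_{i=1}^kc(D_i)\ge k\,c(H_r)-\kappa\big(|\Lambda|-k|H_r|\big).
\end{equation}
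In particular, if $|\Lambda|=k|H_r|$, then $\frac1k\sum_ic(D_i)\ge c(H_r)$. Equality holds only if the sets $D_i+\lambda$ are, up to null sets, the tiles of a honeycomb made of copies of $H_r$.
\end{theorem}

\begin{remark}\quad
\begin{enumerate}
\item[$(a)$] The threshold $r_0$ does not depend on $k$ or $\Lambda$, and \eqref{main} has no error term. Thus Theorem~\ref{thm1} is a crystallization result at a fixed positive density, for a model in which the particles are solutions of a PDE. For point particles in the plane see \cite{T06} and the survey \cite{BL15}.
\item[$(b)$] We do not prove the conjecture of \cite{CL07} for the eigenvalue. Our method needs the cells to be large compared with the spikes, and it does not cover small $r$ or finite $\beta$.
\end{enumerate}
\end{remark}

Our second result concerns bounded domains.

\begin{theorem}\label{thm2}
Let $\Omega\subset\bbr^2$ be a nonempty bounded open set with $|\partial\Omega|=0$. Let $r\ge r_0$, and define $\ve_k$ by $k\ve_k^2|H_r|=|\Omega|$.
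\begin{enumerate}
\item[$(a)$] We have $\displaystyle\lim_{k\to\infty}m_{k,\ve_k}(\Omega)=|\Omega|\,\frac{c(H_r)}{|H_r|}$. The same holds if $\sum_ic_{\ve_k}(D_i)$ is replaced by $k\max_ic_{\ve_k}(D_i)$ in $(\mathcal{P}_{k,\ve_k})$.
\item[$(b)$] Let $D_1^k,\dots,D_k^k\subset\Omega$ be disjoint open sets with $\sum_ic_{\ve_k}(D_i^k)-m_{k,\ve_k}(\Omega)\to0$. Then there are regular hexagons $H_i^k$ of area $|\Omega|/k$ such that
$$
\sum_{i=1}^k|D_i^k\,\triangle\,H_i^k|\to0\quad\text{as }k\to\infty.
$$
\end{enumerate}
\end{theorem}

\begin{remark}\quad
\begin{enumerate}
\item[$(a)$] We start from the way spikes are located in \cite{WZ18}, which builds on \cite{DSW11,LW05}. There the components are rescaled one by one using the Nehari property. The energy is then bounded from below by the exponentially small cost of the tails on a surface separating the two spikes, and this bound is compared with a test configuration. Here the separating set is the whole Voronoi diagram of the spikes. The estimates of \cite{WZ18} identify an exponential rate, whereas \eqref{main} requires the two bounds to agree exactly. Unlike \cite{WZ18}, we use the nondegeneracy of the limit profile, which is known in the plane.
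\item[$(b)$] Two steps give exactness. First, the functions $u_i-\sum_{j\ne i}u_j$, familiar from \cite{CTV03}, turn the unknown free boundaries into linear inequalities on the Voronoi edges. We attach to each edge a nonnegative multiplier that looks the same from both sides and equals the true flux for the honeycomb. This is in the spirit of the paired calibrations of \cite{LM94} and of the edge corrections in \cite{H01}. Second, we interpolate between an exponentially small bound for the remainder in the cell energy and crude bounds for its high derivatives. This gives convexity near the regular hexagon.
\item[$(c)$] The final summation, through an inequality that is affine in the area and in the number of edges of a cell, together with Euler's formula, is the scheme of Fejes T\'oth \cite{FT64}.
\end{enumerate}
\end{remark}

\noindent{\bf\large Notations.} $B_\rho(P)$ is an open disc and $B_\rho=B_\rho(0)$. For $E\subset\bbr^2$ we put
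$$
\|u\|_E^2=\int_E(|\nabla u|^2+u^2),\qquad J_E(u)=\frac12\|u\|_E^2-\frac14\int_Eu^4,
$$
and we omit $E$ when $E=\bbr^2$. Functions in $H_0^1(D)$ are extended by zero. The outer unit normal is $\nu$. We write
$$
H=H_r,\qquad A=|H|=2\sqrt3\,r^2,\qquad \sigma=2/\sqrt3=1.1547\ldots,
$$
so that $\sigma r$ is both the side and the circumradius of $H$. Constants $C$ do not depend on $r$, $k$ or $\Lambda$. The symbol $\tO(e^{-sr})$ denotes a quantity bounded by $e^{-sr+o(r)}$ as $r\to\infty$, uniformly in all other variables.

\section{The limiting problem in $\bbr^2$}

Let $w$ be the positive radial solution of $-\Delta w+w=w^3$ in $H^1(\bbr^2)$, and let $c_0=J(w)$. The known facts that we use are listed in the Appendix. The cost of a straight wall at distance $d$ from the spike will be
$$
I(d)=-\int_\bbr (w\,\partial_1w)(d,s)\,ds .
$$

\begin{lemma}\label{lemI}
There is $C_0>0$ such that, as $d\to\infty$,
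$$
I(d)=(C_0+o(1))d^{-1/2}e^{-2d},\quad I'(d)=-(2+o(1))I(d),\quad I''(d)=(4+o(1))I(d).
$$
Every derivative of $I$ is bounded.
\end{lemma}
\begin{proof}
We have $I^{(j)}(d)=-\frac12\int\partial_1^{j+1}(w^2)(d,s)\,ds$. Proposition~\ref{propw}$(i)$ and the radial equation give $w^{(j)}(\rho)=((-1)^j+o(1))w(\rho)$ for $j\le3$. On $|s|\le d^{2/3}$ it follows that $\partial_1^j(w^2)=((-2)^j+o(1))w^2$, and there $|(d,s)|=d+\frac{s^2}{2d}+o(1)$. The range $|s|>d^{2/3}$ contributes $O(e^{-2d-d^{1/3}/2})$. The asymptotics follow by integrating the Gaussian. The last assertion holds because all derivatives of $w$ decay exponentially.
\end{proof}

Let $\omega$ be a smooth radial cut-off with $0\le\omega\le1$, equal to $1$ on a large disc. Put
$$
\chi_0=\omega w^3,\quad \chi_l=\omega w^2\partial_lw\ \ (l=1,2),\qquad \Pi(\varphi)=\Big(\int\chi_l\varphi\Big)_{l=0,1,2}\in\bbr^3 .
$$

\begin{lemma}\label{lemC}
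One can fix $\omega$, $\gamma\in(0,\frac12)$ and $K>0$ so that the following holds. For every large $R$ there is $\delta>0$ such that
\begin{equation}\label{core}
\|\varphi\|_{B_R}^2-3\int_{B_R}v^2\varphi^2\ge\gamma\|\varphi\|_{B_R}^2-K|\Pi(\varphi)|^2
\end{equation}
for all $\varphi,v\in H^1(B_R)$ with $\|v-w\|_{B_R}\le\delta$.
\end{lemma}
\begin{proof}
Let $Q(\varphi)=\|\varphi\|^2-3\int w^2\varphi^2$. If $\omega=1$ on a large enough disc, Proposition~\ref{propw}$(ii)$ gives $Q(\varphi)\ge3\gamma\|\varphi\|^2-K|\Pi(\varphi)|^2$ on $H^1(\bbr^2)$, for some $\gamma\in(0,\frac16)$ and $K>0$. Take $\xi_1^2+\xi_2^2=1$, where $\xi_1=1$ on $B_{R/2}\supset\operatorname{supp}\omega$, $\xi_1$ is supported in $B_R$, and $|\nabla\xi_i|\le C/R$. With all integrals over $B_R$,
$$
Q(\varphi)=Q(\xi_1\varphi)+Q(\xi_2\varphi)-\int(|\nabla\xi_1|^2+|\nabla\xi_2|^2)\varphi^2 .
$$
For large $R$ we have $Q(\xi_2\varphi)\ge\frac12\|\xi_2\varphi\|_{B_R}^2$. Hence \eqref{core} holds for $v=w$, with $2\gamma$ in place of $\gamma$. Replacing $w$ by $v$ changes the left side by at most $C\delta\|\varphi\|_{B_R}^2$.
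\end{proof}

We now fix $R\ge20$, and the corresponding $\delta$, so that Lemma~\ref{lemC} holds and, for $\rho\ge R$,
\begin{equation}\label{R}
w\le\tfrac1{10},\qquad |w'|\le\tfrac{11}{10}w,\qquad (-\rho ww')'<0,\qquad I'\le-I .
\end{equation}
We also require $\|w\|_{\bbr^2\setminus B_{R-2}}\le\min\{\frac14,\frac1{20C_*}\}$, where $C_*$ is the constant of Proposition~\ref{propD}$(ii)$.

\begin{lemma}\label{lemS}
There is $\eta>0$ with the following property. Let $m\in\bbr^3$ satisfy $|m-\Pi(w)|\le\eta$. Let $D$ be bounded, open and connected, with $c(D)\le c_0+\eta$, and let $u\ge0$ be a ground state of $D$. Then there are $t>0$ and $P\in\bbr^2$ such that $\tilde u=t\,u(\cdot+P)$ satisfies
\begin{equation}\label{spike}
\Pi(\tilde u)=m,\qquad\|\tilde u-w\|\le\delta,\qquad 0\le\tilde u\le\tfrac1{10}\ \text{ outside }B_R .
\end{equation}
If $D'$ is another such set, with point $P'$, and $D\cap D'=\emptyset$, then $D'\cap B_R(P)=\emptyset$ and $|P-P'|\ge4R$.
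\end{lemma}
\begin{proof}
By Proposition~\ref{propw}$(iii)$, after a translation $\|u-w\|\to0$ as $\eta\to0$, uniformly in $D$. The derivative of $(t,P)\mapsto\Pi(t\,w(\cdot+P))$ at $(1,0)$ is diagonal with positive entries. So, on any sufficiently small cube centred at $(1,0)$, Miranda's theorem gives a solution of $\Pi(t\,u(\cdot+P))=m$ once $\eta$ is small. We may therefore assume that $t\to1$ and $\|\tilde u-w\|\to0$ as $\eta\to0$. The pointwise bound follows from Proposition~\ref{propD}$(ii)$ and the choice of $R$.

Put $L=4R+1$ and suppose that $D'$ meets $B_L(P)$. We have $c(B_{L+1})>c_0$, because a compactly supported function cannot attain $c_0$. Hence $D'\not\subset B_{L+1}(P)$ for small $\eta$. Being connected, $D'$ meets every circle $|x-P|=s$, $L<s<L+1$, in an open arc. For almost every such $s$, the function $\tilde u$ vanishes on an arc of $\partial B_s$. The Sobolev inequality on the circle then gives $\|\tilde u-w\|_{H^1(\partial B_s)}\ge w(L+1)/C$. Integrating the square in $s$ contradicts $\|\tilde u-w\|\to0$. Thus $D'\cap B_L(P)=\emptyset$. Finally $D'$ meets $B_1(P')$ for small $\eta$, and so $|P-P'|\ge4R$.
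\end{proof}

\section{The energy of a nearly regular hexagon}

From now on $r$ is large. On the boundary of a convex polygon $E$ with $0\in E$ we put
$$
h=-\partial_\nu w=|w'(|x|)|\,\frac{x\cdot\nu}{|x|}>0,\qquad M(E)=\int_{\partial E}hw .
$$
The equation for $w$ gives, for $\varphi\in H^1(E)$,
\begin{equation}\label{Jw}
J_E'(w)\varphi=-\int_{\partial E}h\varphi,\qquad \|w\|_{E^c}^2=M(E)+\int_{E^c}w^4,
\end{equation}
and therefore
\begin{equation}\label{Jw2}
J_E(w)=c_0-\frac12M(E)-\frac14\int_{E^c}w^4 .
\end{equation}

Indices $j$ are taken modulo $6$. Let
$$
\mathcal W=\Big\{(a,y)\in\bbr^6\times\bbr^6:\ \sum_jy_j=0,\ \ |a_j|,|y_j|<2r^{2/3}\Big\}.
$$
For $(a,y)\in\mathcal W$ put $d_j=r+a_j$ and $\alpha_j=\frac\pi3+\frac{y_j}r$. Let $\nu_1=(1,0)$, and let $\nu_{j+1}$ be $\nu_j$ rotated by $\alpha_j$. Define
$$
E(a,y)=\{x:x\cdot\nu_j<d_j\text{ for all }j\}.
$$
We orient $H$ so that $H=E(0,0)$. The vertices of $E(a,y)$ lie within $O(r^{2/3})$ of those of $H$. The Sobolev and trace constants of these hexagons are bounded independently of $r$. For $E=E(a,y)$ we use the approximate solution given by the method of images,
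$$
Z_E=w-\sum_{j=1}^6w_j,\qquad w_j=w(\cdot-2d_j\nu_j).
$$

\begin{lemma}\label{lemZ}
Let $E=E(a,y)$ and $Z=Z_E$. Then:
\begin{enumerate}
\item[$(i)$] $\|Z-w\|_E=\tO(e^{-r})$, $\Pi(Z-w)=\tO(e^{-2r})$, and $-\Delta Z+Z-Z^3=\tO(e^{-2r})$ in $E$.
\item[$(ii)$] On $\partial E$, the functions $Z$, $\partial_\tau Z$ and $\partial_\nu Z+2h$ are $\tO(e^{-\sigma r})$, where $\partial_\tau$ is the tangential derivative.
\item[$(iii)$] $J_E(Z)=c_0+\sum_jI(d_j)+\tO(e^{-(1+\sigma)r})$.
\end{enumerate}
\end{lemma}
\begin{proof}
In $E$ we have $w_j\le w$, $|w_j|+|\nabla w_j|=\tO(e^{-r})$ and $ww_j\le Ce^{-2d_j}$. Also $|-\Delta Z+Z-Z^3|\le Cw^2\sum_jw_j$. This gives $(i)$.

On the $j$th edge, $w_j=w$ and $\partial_\nu w_j=h$. For $l\neq j$, the distance from $2d_l\nu_l$ to this edge is at least $\sigma r-o(r)$. This gives $(ii)$.

Let $\varphi=Z-w$ and $M=M(E)$. By $(ii)$, on $\partial E$ we have $\varphi=-w+\tO(e^{-\sigma r})$ and $\partial_\nu\varphi=-h+\tO(e^{-\sigma r})$, while $w$ and $h$ are $\tO(e^{-r})$. Up to errors $\tO(e^{-(1+\sigma)r})$, we get from \eqref{Jw}, \eqref{Jw2} and an integration by parts
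$$
J_E(w)=c_0-\tfrac12M,\qquad J_E'(w)\varphi=M,\qquad\|\varphi\|_E^2=\int_{\partial E}\varphi\,\partial_\nu\varphi=M .
$$
The remaining terms in the expansion of $J_E(w+\varphi)$ are bounded by $C\int_Ew^2\varphi^2=\tO(e^{-4r})$. Hence $J_E(Z)=c_0+M+\tO(e^{-(1+\sigma)r})$. Finally $M=\sum_jI(d_j)+\tO(e^{-2\sigma r})$, because the part of the line $x\cdot\nu_j=d_j$ outside $\partial E$ is at distance at least $\sigma r-o(r)$ from $0$.
\end{proof}

Fix a positive ground state $U$ of $H$. By Proposition~\ref{propD}$(iii)$, $U\in H^2(H)$ and $U$ has all the symmetries of $H$. Put $g_*=-\partial_\nu U\ge0$ on $\partial H$.

\begin{lemma}\label{lemU}
We have $\|U-Z_H\|_H+\|g_*-2h\|_{L^2(\partial H)}=\tO(e^{-\sigma r})$. In particular $\Pi(U)-\Pi(w)=\tO(e^{-\sigma r})$.
\end{lemma}
\begin{proof}
Since $c(H)\to c_0$ and $U$ is even, Proposition~\ref{propw}$(iii)$ gives $\|U-w\|\to0$ as $r\to\infty$. Let $\mathcal L=-\Delta+1-3w^2$. For large $r$,
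\begin{equation}\label{inv}
\|\phi\|\le C\|\mathcal L\phi\|_{H^{-1}(H)}\quad\text{for all even }\phi\in H^1_0(H).
\end{equation}
Otherwise there are $r_n\to\infty$ and even $\phi_n$ of norm one with $\mathcal L\phi_n\to0$. Any weak limit is an even element of the kernel of $\mathcal L$, hence zero. Then $\int w^2\phi_n^2\to0$, and testing with $\phi_n$ gives $\|\phi_n\|\to0$, a contradiction.

Let $Z=Z_H$ and $\psi=U-Z$. By Lemma~\ref{lemZ}$(i)$,
\begin{equation}\label{psi}
-\Delta\psi+\psi=(U^2+UZ+Z^2)\psi+\tO(e^{-2r})\quad\text{in }H,
\end{equation}
and $U^2+UZ+Z^2-3w^2\to0$ in $L^2(H)$. Let $b$ be the positively $1$-homogeneous function equal to $-Z$ on $\partial H$. It is even, and $\|b\|_H=\tO(e^{-\sigma r})$ by Lemma~\ref{lemZ}$(ii)$. Applying \eqref{inv} to $\psi-b$ gives $\|\psi\|_H\le o(1)\|\psi\|_H+\tO(e^{-\sigma r})$. Thus $\|\psi\|_H=\tO(e^{-\sigma r})$, and by \eqref{psi} the same bound holds for $\|\Delta\psi\|_{L^2(H)}$.

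On $\partial H$ we have $x\cdot\nu=r$ and $|x|\le\sigma r$. The Rellich identity
$$
\int_{\partial H}\big((x\cdot\nu)|\nabla\psi|^2-2(x\cdot\nabla\psi)\partial_\nu\psi\big)=-2\int_H(x\cdot\nabla\psi)\Delta\psi
$$
therefore gives
$$
\|\partial_\nu\psi\|^2_{L^2(\partial H)}\le C\|\partial_\tau\psi\|^2_{L^2(\partial H)}+C\|\psi\|_H\|\Delta\psi\|_{L^2(H)}=\tO(e^{-2\sigma r}).
$$
Since $\partial_\nu\psi=-g_*-\partial_\nu Z$, Lemma~\ref{lemZ}$(ii)$ completes the proof.
\end{proof}

We can now define the multipliers. Let $T$ be a triangle with apex $0$ and base $e$, and parametrize $e$ affinely by $s\in[0,1]$. Let $h_T(s)$ be the function $h$ on $e$. For an edge of $H$ we write $h_*(s)$ and $g_*(s)$. These two functions are the same for all six edges and are invariant under $s\mapsto1-s$. Call $T$ and $e$ \emph{regular} if the three sides of $T$ differ from $\sigma r$ by at most $r^{3/4}$. Define
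\begin{equation}\label{g}
g_T=\frac{h_T}{h_*}\,g_*\quad\text{if $T$ is regular},\qquad g_T=2h_T\quad\text{otherwise}.
\end{equation}
Then $g_T\ge0$, and $g_T$ is unchanged when $T$ is moved by an isometry fixing $0$. If $T$ is regular, then $h_T/h_*=e^{o(r)}$, and Lemma~\ref{lemU} gives
\begin{equation}\label{gerr}
\|g_T-2h_T\|_{L^2(e)}=\tO(e^{-\sigma r}).
\end{equation}

Let $E\supset B_{2R}$ be a bounded convex polygon. Define $g$ on $\partial E$ edge by edge through \eqref{g}, and put
\begin{gather*}
\cG_E(v)=J_E(v)+\int_{\partial E}gv,\\
\cA(E)=\Big\{v\in H^1(E):\ \Pi(v)=\Pi(U),\ \ \|v-w\|_{B_R}\le\delta,\ \ |v|\le\tfrac1{10}\text{ in }E\setminus B_R\Big\}.
\end{gather*}
Since $U$ is even, $\Pi(U)=(\int\chi_0U,0,0)$. So both objects are invariant under rotations about $0$. For $(a,y)\in\mathcal W$, all edges of $E(a,y)$ are regular.

\begin{lemma}\label{lemG}
There is $\delta_1>0$ such that, for $E=E(a,y)$, the functional $\cG_E$ has a unique minimizer $W_E$ in
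$$
\mathcal B(E)=\{v\in H^1(E):\Pi(v)=\Pi(U),\ \|v-w\|_E\le\delta_1\}.
$$
Moreover $\|W_E-w\|_E=\tO(e^{-r})$, and $G(a,y):=\cG_E(W_E)$ satisfies:
\begin{enumerate}
\item[$(i)$] $\cG_E(v)\ge G(a,y)+\frac\gamma4\|v-W_E\|_E^2$ for all $v\in\cA(E)$;
\item[$(ii)$] $G(a,y)=c_0+\sum_jI(r+a_j)+\tO(e^{-(1+\sigma)r})$;
\item[$(iii)$] $W_H=U$ and $G(0,0)=c(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta_1\le\delta$ and $\|V-w\|_E\le\delta_1$. Let $v$ either satisfy the same bound or belong to $\cA(E)$. Let $v_s$ lie on the segment from $V$ to $v$. Then \eqref{core} applies to $v_s$. In $E\setminus B_R$, \eqref{R} gives $3v_s^2\le\frac1{10}+6f^2$, where $\|f\|_{L^4(E)}\le C\delta_1$. For small $\delta_1$ we conclude that
$$
J_E''(v_s)[\varphi,\varphi]\ge\tfrac\gamma2\|\varphi\|_E^2-K|\Pi(\varphi)|^2 .
$$
By Taylor's formula,
\begin{equation}\label{conv}
\cG_E(v)\ge\cG_E(V)+\cG_E'(V)(v-V)+\tfrac\gamma4\|v-V\|_E^2-\tfrac K2|\Pi(v-V)|^2 .
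\end{equation}
In particular $\cG_E$ is strongly convex on the closed bounded convex set $\mathcal B(E)$.

Let $Z=Z_E$. We have
$$
\cG_E'(Z)\varphi=\int_E(-\Delta Z+Z-Z^3)\varphi+\int_{\partial E}(\partial_\nu Z+g)\varphi .
$$
By Lemmas~\ref{lemZ} and \ref{lemU} and by \eqref{gerr}, both the norm of $\cG_E'(Z)$ and $|\Pi(Z)-\Pi(U)|$ are $\tO(e^{-\sigma r})$. Adding to $Z$ a combination of the $\chi_l$ of this size, we obtain an element of $\mathcal B(E)$ with energy $\cG_E(Z)+\tO(e^{-2\sigma r})$. So $\mathcal B(E)$ is nonempty, and $W_E$ exists and is unique. Inequality \eqref{conv} with $V=Z$ and $v=W_E$ now gives
$$
\|W_E-Z\|_E=\tO(e^{-\sigma r}),\qquad G(a,y)=\cG_E(Z)+\tO(e^{-2\sigma r}).
$$
As $\int_{\partial E}gZ=\tO(e^{-(1+\sigma)r})$, assertion $(ii)$ follows from Lemma~\ref{lemZ}$(iii)$.

Since $\|W_E-w\|_E=\tO(e^{-r})<\delta_1$, the derivative $\cG_E'(W_E)$ vanishes on $\ker\Pi$. So \eqref{conv} with $V=W_E$ gives $(i)$. Finally $U\in\mathcal B(H)$, and $\cG_H'(U)=0$ because $g=g_*$ on $\partial H$. Hence $W_H=U$. As $U=0$ on $\partial H$, we get $\cG_H(U)=J(U)=c(H)$.
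\end{proof}

Let $\Phi=\Phi_{a,y}:H\to E(a,y)$ be the map that fixes $0$, sends vertices to the corresponding vertices, and is linear on each of the six triangles with apex $0$.

\begin{lemma}\label{lemD}
The maps $(a,y)\mapsto W_E\circ\Phi\in H^1(H)$ and $(a,y)\mapsto G(a,y)$ are smooth in $\mathcal W$. For each $n$ we have $|D^nG|\le C_n$ in $\mathcal W$, with $C_n$ independent of $r$.
\end{lemma}
\begin{proof}
For $V\in H^1(H)$ put $\widehat\cG(a,y,V)=\cG_E(V\circ\Phi^{-1})$ and $\widehat\Pi(a,y,V)=\Pi(V\circ\Phi^{-1})$. These are polynomials in $V$, of degrees four and one. Their coefficients depend on $(a,y)$ in three ways.
\begin{itemize}
\item They involve the six matrices of $\Phi$. These equal $\mathrm{Id}+o(1)$ and have bounded derivatives of every order.
\item They involve the functions $\chi_l\circ\Phi$. These are supported in a fixed disc and have bounded derivatives of every order in $(a,y)$.
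\item They involve the boundary coefficient $(g_*/h_*)\,h_T\,|e|/(\sigma r)$. Each derivative of $h_T(s)$ in $(a,y)$ is at most $e^{o(r)}h_*(s)$. So each derivative of this coefficient is at most $e^{o(r)}g_*$, which is $\tO(e^{-r})$ in $L^2(\partial H)$.
\end{itemize}
Hence all derivatives of $\widehat\cG$ and $\widehat\Pi$ are bounded on bounded sets of $H^1(H)$, uniformly in $r$.

The function $V=W_E\circ\Phi$ solves
$$
\partial_V\widehat\cG=\mu\cdot\partial_V\widehat\Pi,\qquad\widehat\Pi=\Pi(U)
$$
for some bounded $\mu\in\bbr^3$. The form $\partial_V^2\widehat\cG$ is uniformly coercive on the kernel of $\partial_V\widehat\Pi$, and $\partial_V\widehat\Pi$ has a uniformly bounded right inverse. So the linearization of this system in $(V,\mu)$ has a uniformly bounded inverse. The implicit function theorem gives a smooth local branch of solutions, and by \eqref{conv} it consists of the minimizers. Differentiating the system repeatedly bounds all derivatives of $(V,\mu)$, and hence those of $G$.
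\end{proof}

Let $\mathcal K=\{(a,y)\in\mathcal W:|a_j|\le200,\ |y_j|\le r^{2/3}\}$.

\begin{proposition}\label{prophex}
For large $r$ there is $\kappa$ with $\frac32I(r)\le\kappa r\le2I(r)$ such that, on $\mathcal K$,
$$
G(a,y)+\kappa|E(a,y)|\ge c(H)+\kappa A+\frac{\kappa}{16}(|a|^2+|y|^2).
$$
\end{proposition}
\begin{proof}
Let $\mathcal R=G-c_0-\sum_jI(r+a_j)$. By Lemmas~\ref{lemI}, \ref{lemG} and \ref{lemD}, we have $|\mathcal R|\le e^{-2.15r}$ and $\|\mathcal R\|_{C^{100}}\le C$ in $\mathcal W$. We apply Proposition~\ref{propint} on unit balls centred at points of $\mathcal K$. As $0.98\cdot2.15>2.1$, this gives
\begin{equation}\label{rem}
|D\mathcal R|+|D^2\mathcal R|\le Ce^{-2.1r}\quad\text{on }\mathcal K .
\end{equation}

Cutting $E$ along the perpendiculars from $0$ to its edges, we find
$$
|E(a,y)|=\sum_j\Big(d_jd_{j+1}\tan\frac{\alpha_j}2-\frac12(d_j-d_{j+1})^2\cot\alpha_j\Big).
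$$
A simultaneous cyclic shift of $a$ and $y$ only rotates $E$, so it leaves $G$ and $|E|$ unchanged. A shift-invariant linear form on $\{\sum_j y_j=0\}$ is a multiple of $\sum_ja_j$. Thus the differentials of $G$ and $|E|$ at $(0,0)$ are such multiples. For $|E|$ the factor is $\sigma r$. For $G$ it is $I'(r)+O(e^{-2.1r})$, by \eqref{rem}. Define
$$
\kappa=-\frac{\partial_{a_1}G(0,0)}{\sigma r}=(\sqrt3+o(1))\frac{I(r)}r .
$$
Then $(0,0)$ is a critical point of $F=G+\kappa|E|$.

On $\mathcal K$, the derivatives $\partial_{a_j}\partial_{a_l}|E|$ and $\partial_{a_j}\partial_{y_l}|E|$ are bounded. The matrix $(\partial_{y_j}\partial_{y_l}|E|)$ is diagonal, with entries $\frac{2}{3\sqrt3}+o(1)>\frac13$. Also $I''(r+a_j)\ge I(r)/C$, by Lemma~\ref{lemI}. So the second derivative of $F$ in a direction $(\dot a,\dot y)$ is at least
$$
\frac{I(r)}{C}|\dot a|^2+\kappa\Big(\frac14|\dot y|^2-C|\dot a|^2\Big)-Ce^{-2.1r}(|\dot a|^2+|\dot y|^2).
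$$
For large $r$ this is at least $\frac\kappa8(|\dot a|^2+|\dot y|^2)$. Since $\mathcal K$ is convex and $F(0,0)=c(H)+\kappa A$, the proof is complete.
\end{proof}

\section{The energy of an arbitrary cell}

In this section $E\supset B_{2R}$ is a bounded convex polygon with $n$ edges, and $d=\operatorname{dist}(0,\partial E)$. We first prove a lower bound that is less precise than Lemma~\ref{lemG} but holds for every shape.

\begin{lemma}\label{lemcrude}
For all $v\in\cA(E)$ we have $\cG_E(v)\ge c_0+\frac12I(d)-\tO(e^{-(1+\sigma)r})$.
\end{lemma}
\begin{proof}
Put $\varphi=v-w$, $M=M(E)$, $N=\|\varphi\|_{E\setminus B_R}$ and $\varrho=g-2h$. By \eqref{R} and \eqref{Jw}, $\int_{E^c}w^4\le M/99$. So \eqref{Jw2} gives $J_E(w)\ge c_0-0.51M$. We expand $J_E$ about $w$, using \eqref{core} in $B_R$ and $|w+s\varphi|\le\frac1{10}$, $0\le s\le1$, outside $B_R$. Since $\Pi(\varphi)=\tO(e^{-\sigma r})$ by Lemma~\ref{lemU}, we obtain
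\begin{equation}\label{exp}
\cG_E(v)\ge c_0+1.49M+\int_{\partial E}h\varphi+0.48N^2+\int_{\partial E}\varrho\,(w+\varphi)-\tO(e^{-2\sigma r}).
\end{equation}

Let $X=\vartheta(|x|)\,x/|x|$, where $\vartheta=0$ on $[0,R]$, $\vartheta=1$ on $[2R,\infty)$, and $\vartheta$ is affine in between. Then $|X|\le1$ and $\operatorname{div}X\le2/R\le0.1$. Hence
\begin{equation}\label{trace}
\int_{\partial E}\frac{x\cdot\nu}{|x|}\varphi^2=\int_E\operatorname{div}(\varphi^2X)\le1.1N^2 .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{R} and \eqref{trace},
$$
\int_{\partial E}h|\varphi|\le\Big(\int_{\partial E}|w'|h\Big)^{1/2}(1.1N^2)^{1/2}\le1.1\sqrt M\,N\le0.76M+0.4N^2 .
$$

The function $\varrho$ vanishes except on regular edges. There are at most six of these, and on them $|x|\ge r-o(r)$ and $x\cdot\nu\ge|x|/2$. By \eqref{gerr} and \eqref{trace},
$$
\int_{\partial E}|\varrho|\,(w+|\varphi|)\le0.08N^2+\tO(e^{-(1+\sigma)r}).
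$$
So \eqref{exp} gives $\cG_E(v)\ge c_0+\frac12M-\tO(e^{-(1+\sigma)r})$.

It remains to show that $M\ge I(d)$. Let $f(\rho)=-\rho w(\rho)w'(\rho)$, and let $\rho=\rho_E(\theta)$ describe $\partial E$ in polar coordinates. The polygon lies in a half-plane whose boundary is at distance $d$ from $0$, and $f$ is positive and decreasing on $[R,\infty)$. Therefore
$$
M=\int_0^{2\pi}f(\rho_E(\theta))\,d\theta\ge\int_{-\pi/2}^{\pi/2}f\Big(\frac{d}{\cos\theta}\Big)d\theta=I(d).\qedhere
$$
\end{proof}

Let $b_0=\frac{2\pi}9-\frac1{\sqrt3}=0.12\ldots$. We define the \emph{defect} of $v\in\cA(E)$ by
$$
\mathcal D(E,v)=\cG_E(v)-c(H)+\kappa\big(|E|-A+b_0r^2(n-6)\big).
$$

\begin{proposition}\label{propcell}
Let $r$ be large and $v\in\cA(E)$. Then either $\mathcal D(E,v)\ge I(r)$, or, after a rotation, $E=E(a,y)$ with $(a,y)\in\mathcal K$ and
\begin{equation}\label{defect}
\mathcal D(E,v)\ge\frac\kappa{16}(|a|^2+|y|^2)+\frac\gamma4\|v-W_E\|_E^2 .
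\end{equation}
In particular $\mathcal D(E,v)\ge0$, and equality forces $E=H$ and $v=U$ up to a rotation.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemG}, $c(H)\le c_0+7I(r)$. With Lemma~\ref{lemcrude} this gives
\begin{equation}\label{c1}
\cG_E(v)-c(H)\ge\tfrac12I(d)-8I(r).
\end{equation}

Let $\alpha_1,\dots,\alpha_n\in(0,\pi)$ be the exterior angles of $E$, so that $\sum_j\alpha_j=2\pi$. Put
$$
\tau(\alpha)=\tan\frac\alpha2-\frac1{\sqrt3}-\frac23\Big(\alpha-\frac\pi3\Big),\qquad\Theta=\sum_j\tau(\alpha_j).
$$
By convexity $\tau(\alpha)\ge(\alpha-\frac\pi3)^2/C$ on $(0,\pi)$. For $0<s\le\min\{d,r\}$, let $E_s\subset E$ be the polygon circumscribed about $B_s$ with the same normals as $E$. Then
$$
|E_s|=s^2\sum_j\tan\frac{\alpha_j}2=s^2\big(\Theta+2\sqrt3-b_0(n-6)\big).
$$
Since $n\ge3$, we have $2\sqrt3-b_0(n-6)\le4$. Hence
$$
|E|-A+b_0r^2(n-6)\ge s^2\Theta+|E\setminus E_s|-8r(r-s).
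$$
Together with \eqref{c1} and $\kappa r\le2I(r)$, this yields
\begin{equation}\label{c2}
\mathcal D(E,v)\ge\tfrac12I(d)-\big(8+16(r-s)\big)I(r)+\kappa\big(s^2\Theta+|E\setminus E_s|\big).
\end{equation}

{\bf Case 1:} $d\le r-10$. Take $s=d$. By \eqref{R}, $I(d)\ge e^{r-d}I(r)$. As $\frac12e^t-8-16t\ge1$ for $t\ge10$, we get $\mathcal D(E,v)\ge I(r)$.

{\bf Case 2:} $d>r-10$. Take $s=r-10$. Then \eqref{c2} gives
$$
\mathcal D(E,v)\ge I(r)\Big(-168+\frac{3}{2r}\big((r-10)^2\Theta+|E\setminus E_s|\big)\Big).
$$
If $\Theta\ge200/r$, this is at least $I(r)$. Suppose that $\Theta<200/r$. Then $\alpha_j=\frac\pi3+O(r^{-1/2})$ for all $j$, and so $n=6$. If some edge line of $E$ is at distance at least $r+200$ from $0$, then $E\setminus E_s$ contains a trapezoid of height $210$ whose parallel sides have length $(\sigma+o(1))r$. So $|E\setminus E_s|\ge200r$, and again $\mathcal D(E,v)\ge I(r)$.

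Otherwise, after a rotation, $E=E(a,y)$ with $-10<a_j<200$ and $y_j=O(\sqrt r)$. Thus $(a,y)\in\mathcal K$, and \eqref{defect} follows from Lemma~\ref{lemG}$(i)$ and Proposition~\ref{prophex}. The last assertion uses Lemma~\ref{lemG}$(iii)$.
\end{proof}

\section{The locations of the spikes}

Let $\eta$ be given by Lemma~\ref{lemS}. We fix $r_0$ so large that, for $r\ge r_0$, the results of Sections 3 and 4 hold and
\begin{equation}\label{r0}
|\Pi(U)-\Pi(w)|\le\eta,\qquad c(H)+\kappa A\le c_0+\frac\eta2 .
\end{equation}
This is possible because $c(H)\to c_0$ and $\kappa A=O(rI(r))\to0$.

Let $\Lambda$ and $D_1,\dots,D_k$ be as in Theorem~\ref{thm1}. Call $D_i$ \emph{good} if $c(D_i)\le c_0+\eta$, and number the sets so that the good ones are $D_1,\dots,D_{k'}$. For $i\le k'$, take a ground state $u_i\ge0$ of $D_i$. By Proposition~\ref{propD}$(i)$ it is a ground state of one connected component of $D_i$. Lemma~\ref{lemS}, applied to this component with $m=\Pi(U)$, gives $t_i$ and $P_i$.

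We extend these data by $\Lambda$-periodicity, and let the indices $i,j,l$ run over all translates unless a range is indicated. The points $P_i$ are at mutual distance at least $4R$. Their Voronoi cells
$$
E_i=\{x:|x-P_i|<|x-P_j|\text{ for all }j\ne i\}
$$
are bounded convex polygons, and $E_i\supset B_{2R}(P_i)$. Let $n_i$ be the number of edges of $E_i$. Put
$$
v_i=t_iu_i-\sum_{j\ne i}t_ju_j .
$$
The sum is locally finite, so $v_i\in H^1_{loc}(\bbr^2)$.

\begin{proposition}\label{propsum}
We have $v_i(\cdot+P_i)\in\cA(E_i-P_i)$. The corresponding defects $\mathcal D_i\ge0$ satisfy
\begin{equation}\label{sum}
\sum_{i=1}^kc(D_i)-k\,c(H)+\kappa(|\Lambda|-kA)\ge\sum_{i=1}^{k'}\mathcal D_i+\frac\eta2(k-k').
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{r0}, each set that is not good satisfies $c(D_i)-c(H)-\kappa A\ge\eta/2$. So \eqref{sum} holds if $k'=0$, and in general it suffices to prove it when $k=k'\ge1$.

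By Lemma~\ref{lemS}, $v_i=t_iu_i$ in $B_R(P_i)$. If $x\in E_i\setminus B_R(P_i)$, then $|x-P_j|\ge R$ for all $j$, and at most one $u_j$ is nonzero at $x$. So $|v_i(x)|\le\frac1{10}$ by \eqref{spike}. This proves the first assertion.

Since $u_i$ is a ground state, $c(D_i)=\max_{t>0}J(tu_i)\ge J(t_iu_i)$. The $u_j$ vanish outside disjoint open sets. Hence the energy density of any $v_i$ equals, almost everywhere, the sum of the energy densities of all the $t_ju_j$. Up to a null set, $E_1\cup\dots\cup E_k$ is a fundamental domain of $\Lambda$. Therefore
\begin{equation}\label{s1}
\sum_{i=1}^kc(D_i)\ge\sum_{i=1}^kJ(t_iu_i)=\sum_{i=1}^kJ_{E_i}(v_i).
\end{equation}

Let $e$ be the common edge of $E_i$ and $E_j$. The triangles with base $e$ and apexes $P_i$ and $P_j$ are mirror images. So \eqref{g} defines the same function $g\ge0$ on $e$ from both sides. Moreover
$$
v_i+v_j=-2\sum_{l\ne i,j}t_lu_l\le0\quad\text{in }\bbr^2,
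$$
and so $\int_eg\,(v_i+v_j)\le0$. Modulo $\Lambda$, each edge occurs exactly twice among the edges of $E_1,\dots,E_k$, once from each side. Consequently $\sum_{i=1}^k\int_{\partial E_i}gv_i\le0$. With \eqref{s1} this gives
\begin{align*}
\sum_{i=1}^kc(D_i)&\ge\sum_{i=1}^k\cG_{E_i-P_i}\big(v_i(\cdot+P_i)\big)\\
&=\sum_{i=1}^k\Big(\mathcal D_i+c(H)-\kappa(|E_i|-A)-\kappa b_0r^2(n_i-6)\Big).
\end{align*}
Now $\sum_{i=1}^k|E_i|=|\Lambda|$. Every vertex of the Voronoi diagram has degree at least three, so Euler's formula on the torus gives $\sum_{i=1}^kn_i\le6k$. This proves \eqref{sum}.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm1}:}\quad Inequality \eqref{main} follows from \eqref{sum}. If equality holds, then $k'=k$ and all $\mathcal D_i$ vanish. By Proposition~\ref{propcell}, each $E_i$ is a congruent copy of $H$, and $v_i>0$ almost everywhere in $E_i$. The Voronoi diagram is edge-to-edge, so it is a honeycomb. Since $v_i\le0$ almost everywhere outside $D_i$, we have $|E_i\setminus D_i|=0$. The $E_i$ cover the plane up to a null set and the $D_i$ are disjoint. Hence $|D_i\,\triangle\,E_i|=0$.\hfill$\Box$

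\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm2}:}\quad Let $\Omega_k=\Omega/\ve_k$, so that $|\Omega_k|=kA$. We work in $\Omega_k$ with the cost $c$.

\emph{Upper bound.} Let $r'<r$. For large $k$, the set $\Omega_k$ contains $k$ tiles of a honeycomb made of copies of $H_{r'}$. Dilating $U$ shows that $c(H_{r'})\le(r/r')^2c(H)$. Letting $r'\to r$, we obtain partitions of $\Omega_k$ with $\max_ic(D_i)\le c(H)+o(1)$.

\emph{Lower bound.} Let $D_1,\dots,D_k\subset\Omega_k$ be disjoint nonempty open sets. Fix a honeycomb made of copies of $H$, with lattice $\Lambda_0$. Let $q_k$ be the number of its tiles that meet $\Omega_k$. Since $|\partial\Omega|=0$, we have $q_k=k+o(k)$. Let $\Lambda=p\Lambda_0$, with the integer $p$ so large that no tile meets two translates $\Omega_k+\lambda$, $\lambda\in\Lambda$.

We apply Proposition~\ref{propsum} to the family formed by the sets $D_i+\lambda$ and by all tiles that meet no translate of $\Omega_k$. This family has $k+p^2-q_k$ members per period, and $|\Lambda|=p^2A$. The added tiles are good and each costs exactly $c(H)$. Dropping their defects, we get
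\begin{equation}\label{low}
\sum_{i=1}^kc(D_i)-k\,c(H)+\kappa A(q_k-k)\ge\sum_{i\le k,\ D_i\text{ good}}\mathcal D_i+\frac\eta2\,\#\{i\le k:D_i\text{ not good}\}.
\end{equation}
Thus $\sum_ic(D_i)\ge k\,c(H)-o(k)$. Multiplying the two bounds by $\ve_k^2=|\Omega|/(kA)$ proves $(a)$ for the sum. It also proves $(a)$ for the maximum, which is at least the mean.

\emph{Shape of the cells.} In the situation of $(b)$, take $D_i=D_i^k/\ve_k$. By $(a)$, the left side of \eqref{low} is $o(k)$. So, for each $\theta>0$, all but $o(k)$ of the $D_i$ are good and satisfy $\mathcal D_i\le\theta$. If $D_i$ is good and $\mathcal D_i<I(r)$, then $E_i$ is the image of some $E(a,y)$ under a rigid motion taking $0$ to $P_i$, and \eqref{defect} holds. In this case let $H^{(i)}$ be the image of $H$ under the same motion. For the other indices, let $H^{(i)}$ be any copy of $H$.

Fix $\epsilon>0$, and recall that $r$ is fixed. By Lemma~\ref{lemD}, $W_E\circ\Phi\to U$ in $H^1(H)$ as $(a,y)\to0$. Also $U>0$ in $H$, and $v_i\le0$ almost everywhere outside $D_i$. So \eqref{defect} provides $\theta>0$ such that $\mathcal D_i\le\theta$ implies $|H^{(i)}\setminus D_i|\le\epsilon$. Since $\sum_i|D_i|\le kA$,
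$$
\sum_{i=1}^k|D_i\,\triangle\,H^{(i)}|=\sum_{i=1}^k\big(2|H^{(i)}\setminus D_i|+|D_i|-A\big)\le2\epsilon k+o(k).
$$
As $\epsilon$ is arbitrary, $(b)$ follows with $H_i^k=\ve_kH^{(i)}$.\hfill$\Box$

\section{Appendix}

We collect here the classical results used above.

\begin{proposition}\label{propw}
Up to translation, $-\Delta w+w=w^3$ has exactly one positive solution in $H^1(\bbr^2)$. It is radial, $w'<0$ on $(0,\infty)$, and the following hold.
\begin{enumerate}
\item[$(i)$] As $\rho\to\infty$, $\rho^{1/2}e^{\rho}w(\rho)$ has a positive limit and $w'/w\to-1$. All derivatives of $w$ are $O(e^{-|x|})$.
\item[$(ii)$] The kernel of $-\Delta+1-3w^2$ in $H^1(\bbr^2)$ is spanned by $\partial_1w$ and $\partial_2w$. There are $\gamma_0,K_0>0$ such that, for all $\varphi\in H^1(\bbr^2)$,
$$
\|\varphi\|^2-3\int w^2\varphi^2\ge\gamma_0\|\varphi\|^2-K_0\Big[\Big(\int w^3\varphi\Big)^2+\sum_{l=1}^2\Big(\int w^2\partial_lw\,\varphi\Big)^2\Big].
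$$
\item[$(iii)$] We have $c_0=c(\bbr^2)$. If $u_n\ge0$, $u_n\ne0$, $J'(u_n)u_n=0$ and $J(u_n)\to c_0$, then suitable translates of $u_n$ converge to $w$ in $H^1(\bbr^2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
See \cite{GNN81} for symmetry and decay, \cite{K89,W85} for uniqueness and $(ii)$, and \cite{L84} for $(iii)$.
\end{proof}

\begin{proposition}\label{propD}
Let $D\subset\bbr^2$ be nonempty, bounded and open.
\begin{enumerate}
\item[$(i)$] There is a ground state of $D$, that is, a solution $u\ge0$, $u\neq0$, of $-\Delta u+u=u^3$ in $H_0^1(D)$ with $J(u)=c(D)$. It is positive in one connected component of $D$ and vanishes in the others.
\item[$(ii)$] There is an absolute constant $C_*$ such that $\operatorname*{ess\,sup}_{B_1(x)}u\le C_*\|u\|_{B_2(x)}$ whenever $\|u\|_{B_2(x)}\le1$.
\item[$(iii)$] If $D$ is a convex polygon, then $u\in H^2(D)$, and $u$ is symmetric about every axis of symmetry of $D$.
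\end{enumerate}
\end{proposition}
\begin{proof}
Existence follows from the compact embedding $H_0^1(D)\subset L^4(D)$. Every nonzero restriction of $u$ to a component is a solution with energy at least $c(D)$, so there is only one. The extension of $u$ by zero satisfies $-\Delta u\le u^3$ in $\bbr^2$. Hence $(ii)$ follows from \cite[Theorem 8.17]{GT98} and the Sobolev inequality. For $(iii)$ see \cite[Theorem 3.2.1.2]{G85} and \cite[Theorem 1.3]{BN91}.
\end{proof}

\begin{proposition}\label{propint}
Let $B$ be a closed unit ball in a Euclidean space and let $n\ge3$. There is $C$, depending only on $n$ and the dimension, such that
$$
\|f\|_{C^2(B)}\le C\|f\|_{C^0(B)}^{1-2/n}\|f\|_{C^n(B)}^{2/n}\quad\text{for all }f\in C^n(B).
$$
\end{proposition}
\begin{proof}
This is a case of the Gagliardo--Nirenberg inequality \cite{N59}.
\end{proof}

\end{document}
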